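\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\widetilde M}
\newcommand{\h}{{\rm h}_{\rm top}(g)}
\newcommand{\q}{/\!/}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Zero entropy and ellipticity over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a closed manifold carries a smooth metric with zero topological entropy, then over every field its universal covering has finite dimensional homology and polynomially growing loop space homology. Over $\Q$ this proves a conjecture of Paternain and Petean, who established it in dimensions four and five. The main step is that a cocommutative Hopf algebra of finite depth is either elliptic or has a finitely generated subalgebra of exponential growth. It also follows that the mod $p$ loop space homology of a finite simply connected complex grows either polynomially or exponentially. An example in dimension nine shows that loop space homology cannot give the corresponding finiteness over $\Z$.
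\end{abstract}

\maketitle

\section{Introduction}

Consider a closed connected manifold $M$ with a $C^\infty$ Riemannian metric $g$, and write $\M$ for its universal covering. By a theorem of Ma\~n\'e \cite{Man}, the topological entropy $\h$ of the geodesic flow is the exponential growth rate in $T$ of the average number of geodesic arcs of length at most $T$ between two points. We are concerned with what the condition $\h=0$ says about $\M$.

Dinaburg \cite{D} showed that it forces $\pi_1(M)$ to grow subexponentially. When $\pi_1(M)$ is finite, results of Gromov \cite{G1} and Yomdin \cite{Y} show that the homology of the pointed loop space $\Omega\M$ grows subexponentially, and hence that $\M$ is rationally elliptic; see \cite{P}. When $\pi_1(M)$ is infinite, $\M$ may have infinitely generated homology. To handle this case Paternain and Petean proved the following criterion \cite[Technical Lemma]{PP}. Let $K$ be a finite simply connected CW complex, $f:K\to M$ a map, and $R_j(f)$ the rank of $H_j(\Omega f;\F)$ for some field $\F$. Then
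\begin{equation}\label{pp}
\limsup_{i\to\infty}\frac1i\log\sum_{j\le i}R_j(f)>0
\quad\Longrightarrow\quad \h>0\ \text{ for every } g.
\end{equation}
They asked whether such an $f$ exists whenever $\pi_1(M)$ grows subexponentially and $H_*(\M;\Q)$ is infinite dimensional. They also conjectured that if $\h=0$, then $\M$ has the rational homotopy type of a finite elliptic complex. They proved this for nilpotent manifolds and in dimensions four and five.

The closest later result known to us is due to Frauenfelder and Schlenk \cite{FS}. They assume that $\pi_1(M)$ is virtually polycyclic and that $H_m(\M;\F)$ is infinite dimensional, where $m$ is the first degree in which $H_*(\M;\Z)$ is not finitely generated. They obtain a lower bound of order $e^{\sqrt T}$ for the homology carried by loops of length at most $T$. This is not enough for positive entropy.

We prove the conjecture in all dimensions and over all fields. The argument rests on a statement about Hopf algebras, which will always be graded, connected and cocommutative. Let $G^\vee$ be the graded dual of $G$. We say that $G$ has \emph{finite depth} if $\Tor^G_m(\F,G^\vee)\ne0$ for some $m$. For $G$ of finite type this is the usual condition $\Ext_G^m(\F,G)\neq0$. We call $G$ \emph{elliptic} if it can be reduced to $\F$ by dividing finitely many times by a central sub-Hopf algebra generated by one primitive element. Such an algebra is finitely generated and nilpotent, so it is elliptic in the sense of \cite{EHA}, and it grows polynomially.

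\medskip

\noindent{\bf Algebraic Lemma.} {\it Let $G$ be a Hopf algebra of finite depth over a field, not necessarily of finite type. Then either $G$ is elliptic, or it contains a finitely generated sub-Hopf algebra of exponential growth.}

\medskip

Call a simply connected space $X$ \emph{$\F$-elliptic} if $H_*(X;\F)$ is finite dimensional and the Hopf algebra $H_*(\Omega X;\F)$ is elliptic. Taking $X=\M$ in the next theorem answers the question of \cite{PP}, with no assumption on the fundamental group.

\medskip

\noindent{\bf Theorem A.} {\it Let $\F$ be a field and $X$ a simply connected CW complex with $H_i(X;\F)=0$ for all large $i$. Exactly one of the following holds:
\begin{enumerate}
\item $X$ is $\F$-elliptic;
\item there are a finite simply connected complex $K$, a map $f:K\to X$ and $c>1$ such that $\sum_{j\le i}R_j(f)\ge c^i$ for all large $i$.
\end{enumerate}
If $\F=\Q$, then $K$ can be taken to be a wedge of spheres.}

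\medskip

In positive characteristic this has content even when $X$ is finite.

\medskip

\noindent{\bf Corollary.} {\it For a finite simply connected complex $X$ and any field $\F$, the sums $\sum_{j\le i}\dim H_j(\Omega X;\F)$ grow either polynomially or exponentially.}

\medskip

For $\F=\Q$ this is the dichotomy of F\'elix, Halperin and Thomas \cite{IHES}. In characteristic $p$ the same authors proved the lower bound $c^{\sqrt i}$ in the non-elliptic case \cite{ES2}. The exponential bound has, as far as we know, remained a conjecture; see \cite[\S7.1]{FLS}.

Our main result is the following.

\medskip

\noindent{\bf Theorem B.} {\it Let $M$ be a closed manifold admitting a smooth metric with zero topological entropy. Then $\M$ is $\F$-elliptic for every field $\F$. In particular, $\M$ has the rational homotopy type of a finite simply connected elliptic complex. If $\pi_1(M)$ is infinite, then the $\ell_2$-Betti numbers and the Euler characteristic of $M$ vanish, and so does the signature when it is defined.}

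\medskip

One would like to conclude that $\M$ is homotopy equivalent to a finite complex. Frauenfelder and Schlenk conjectured \cite[Remarks 1.2]{FS} that otherwise the rank of the homology of $\Omega\M$ carried by loops of length at most $T$ grows exponentially. Corollary \ref{length} proves this whenever some field detects the failure of finiteness. In general it is false.

\medskip

\noindent{\bf Theorem C.} {\it There is a closed $9$-manifold $M$ with $\pi_1(M)=\Z$ and $H_3(\M;\Z)\cong\Z[1/2]$ such that $\dim H_i(\Omega\M;\F)\le i+1$ for every $i$ and every field $\F$. The subgroup of $H_*(\Omega\M;\Z)$ carried by loops of length at most $T$ is generated by $O(T^2)$ elements.}

\medskip

We do not know whether this manifold has a metric of zero entropy. So we leave open whether $\h=0$ implies that $\M$ is homotopy equivalent to a finite complex. Nor do we decide whether it implies that $\pi_1(M)$ is virtually nilpotent.

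Several ideas below come from F\'elix, Halperin, Thomas and their collaborators. These include depth and its finiteness for loop spaces \cite{rad,FHLT}, the passage to finitely generated subalgebras \cite{EHA}, and the principle that finite depth forces large orbits in homology \cite{poly}. Lemma \ref{slow} is in substance theirs \cite{EHA,ES2}. The new ingredient is Proposition \ref{key}, a form of that principle with control on degrees. Its weighted dimension count is in the spirit of Golod and Shafarevich, and Lemma \ref{scale} is a relative of Borel's growth lemma.

\section{Proof of the Algebraic Lemma}

\subsection{Conventions}
Modules are graded and the Koszul sign rule is understood. The word \emph{degree} refers to the internal grading. We write $V(z)=\sum_n(\dim V_n)z^n$ for $0<z<1$. A Hopf algebra $G$ of finite type has \emph{subexponential growth} if $G(z)<\infty$ for all such $z$, and \emph{exponential growth} otherwise.

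Put $H_q(G;B)=\Tor_q^G(\F,B)$. It is computed by the bar complex $\bar G^{\otimes q}\otimes B$, where $\bar G$ is the augmentation ideal. The dual $G^\vee$ lies in degrees $\le0$ and is a left $G$-module by $(a\phi)(x)=\pm\phi(xa)$. For real $b$, let $D_b(G)\subset G^\vee$ be the submodule of elements of degree $\geq-b$. We use three standard facts.

\smallskip

(H1) $G$ is free over any sub-Hopf algebra $F$ \cite[\S4]{MM}. Hence if $F$ has finite type, the $F$-module $G^\vee$ is a direct sum of copies of $F^\vee$, each shifted down by some $y\ge0$. The submodule $D_b(G)$ is the sum of the corresponding copies of $D_{b-y}(F)$.

\smallskip

(H2) For a normal sub-Hopf algebra $J\subset G$ there is a natural degree preserving spectral sequence \cite[XVI.6]{CE}
\[E^2_{pq}=H_p(G\q J;H_q(J;B))\Longrightarrow H_{p+q}(G;B).\]
Suppose that $m+1$ composable maps of modules each induce zero on $E^2_{pq}$ in degrees $\le b$, for all $p,q\le m$. Then their composite induces zero on $H_q(G;-)$ in degrees $\le b$, for all $q\le m$. Indeed each map lowers a filtration with at most $m+1$ steps.

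\smallskip

(H3) Let $G$ have finite type and let $l_n=l_n(G)$ be the dimension of its space of primitives of degree $n$. Then $G^\vee$ is a graded commutative algebra, minimally generated by $l_n$ elements in each degree $-n$. The elements of degree $>-k$ generate a sub-Hopf algebra, which is dual to a quotient of $G$. Let $G\langle k\rangle$ be the Hopf kernel of this quotient. It is normal in $G$, and its dual is $G^\vee$ modulo the generators of degree $>-k$ \cite[\S\S3--4]{MM}. Therefore, if $z^k\le1/2$,
\begin{equation}\label{tail}
G\langle k\rangle(z)\le\prod_{n\ge k}(1-z^n)^{-l_n}\le\exp\Big(2\sum_{n\ge k}l_nz^n\Big).
\end{equation}

\subsection{Two lemmas}
The first lemma finds a scale $k$ at which the primitives of degree in $[k,2k)$ far outweigh those of higher degree.

\begin{Lemma}\label{scale}
Let $C\ge1$ and $t_0\ge16$ satisfy $C\log t\le\sqrt t$ for all $t\ge t_0$. Let $l_n\ge0$ be such that $\sum l_nz^n<\infty$ for all $z<1$, and suppose that $\sum_{k_0\le n<2k_0}l_n\ge e^{2t_0}$ for some $k_0\geq1$. Then there are an integer $k\ge1$ and a number $t\ge t_0$ such that, with $\tau=t/k$ and $z=\exp(-(t-C\log t)/k)$,
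\[
\sum_{n\ge k}l_ne^{-\tau n}=1,\qquad
\sum_{n\ge2k}l_nz^n\le1,\qquad
\sum_{k\le n<2k}l_nz^n\ge t^C-1 .
\]
\end{Lemma}

\begin{proof}
Put $\Phi_k(\tau)=\sum_{n\ge k}l_ne^{-\tau n}$ and $\tau_k=\inf\{\tau>0:\Phi_k(\tau)\le1\}$. Then $\tau_k\to0$, and $\Phi_k(\tau_k)=1$ if $\tau_k>0$. Let $k_i=2^ik_0$ and $u_i=k_i\tau_{k_i}$. Since $\Phi_{k_0}(t_0/k_0)>1$, we have $u_0\ge t_0$.

Suppose that $u_{i+1}>2(u_i-C\log u_i)$ whenever $u_i\ge t_0$. By induction $u_i\ge(3/2)^it_0$ for all $i$, and
\[\tau_{k_{i+1}}/\tau_{k_i}=u_{i+1}/(2u_i)\ge1-u_i^{-1/2}.\]
The product of the right hand sides is positive, which contradicts $\tau_k\to0$.

So for some $k=k_i$ we have $t:=u_i\ge t_0$ and $\tau_{2k}\le\delta:=(t-C\log t)/k$. This gives the first two assertions. The third follows from the second and from $\Phi_k(\delta)\ge e^{k(\tau-\delta)}\Phi_k(\tau)=t^C$.
\end{proof}

The second lemma replaces the use of regular sequences, which need not exist in our situation.

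\begin{Lemma}\label{tensor}
Let $S=S_0\otimes\dots\otimes S_m$ be a tensor product of connected graded commutative algebras of finite type, and $N$ a right $S$-module. Suppose that $Ns_i=0$ for some non-zero homogeneous $s_i\in S_i$, $0\le i\le m$, and let $c=\sum\deg s_i$. Then the inclusion $\F=D_0(S)\to D_c(S)$ induces zero on $\Tor_p^S(N,-)$ for all $p\le m$.
\end{Lemma}

\begin{proof}
Let $B_i=D_{\deg s_i}(S_i)$. The inclusion factors through $\bigotimes B_i$. As $s_i\ne0$, the generator of $\F\subset B_i$ equals $s_i\phi_i$ for some $\phi_i\in B_i$. Take free $S_i$-resolutions $Q_i\to\F$ and $Q_i'\to B_i$ with $Q_{i,0}=S_i$. We can lift $\F\to B_i$ to a chain map $\psi_i$ with $\psi_i(Q_{i,0})\subset s_iQ'_{i,0}$.

Now $\psi=\bigotimes\psi_i$ is a map of free $S$-resolutions lifting $\F\to\bigotimes B_i$. If $p_0+\dots+p_m\le m$, then some $p_i$ is zero, so $\psi$ sends $Q_{0,p_0}\otimes\dots\otimes Q_{m,p_m}$ into multiples of $s_i$. Hence $N\otimes_S\psi$ vanishes on $p$-chains for $p\le m$.
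\end{proof}

\subsection{The main estimate}

\begin{Proposition}\label{key}
Given $m\geq 0$ and $b_0\ge0$, there is a number $r=r(m,b_0)$ with the following property. Let $G$ be a Hopf algebra of finite type and subexponential growth with $\sum_{k_0\le n<2k_0}l_n(G)\ge r$ for some $k_0$. Then
\[H_m(G;D_{b_0}(G))\longrightarrow H_m(G;G^\vee)\]
is zero in degrees $\le b_0$.
\end{Proposition}

\begin{proof}
We may extend scalars and assume that $\F$ is algebraically closed. Let $C=(m+1)(2m+3)+3$. Choose $t_0\ge\max\{b_0,20(m+1)\}$ as in Lemma \ref{scale}, and put $r=e^{2t_0}$. Let $k,t,\tau,z$ be given by that lemma. Note that $z\ge e^{-\tau}$ and $z^k\le1/2$. Set
\[J=G\langle k\rangle,\qquad I=J\langle2k\rangle,\qquad S=J\q I.\]
By \eqref{tail},
\begin{equation}\label{small}
J(e^{-\tau})\le e^2,\qquad I(z)\le e^2 .
\end{equation}

The algebra $S^\vee\subset J^\vee$ is generated by elements with degree in $(-2k,-k]$. These are primitive for degree reasons, so $S^\vee$ is cocommutative and $S$ is commutative. By Borel's theorem \cite[Theorem 7.11]{MM}, the algebra $S$ is a tensor product of algebras with one generator. For $k\le n<2k$ exactly $l_n$ of these generators have degree $n$. Call them the \emph{short} generators and give each the weight $z^n\le1$. Their total weight is at least $t^C-1$.

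\smallskip

\emph{Step 1. Let $k\le b\le kt^{C-3}$. For $p,q\le m$, the inclusion $D_b(J)\to D_{t^2b}(J)$ induces zero on $H_p(S;H_q(I;-))$ in degrees $\le b$.}

Let $B=D_b(J)$ and $N=\bigoplus_{q\le m}H_q(I;B)$, made into a right $S$-module by the antipode. By \eqref{small} and the bar complex,
\[
B(z)\le e^{2\tau b}J(e^{-\tau})\le e^{2+2\tau b},\qquad
N(z)\le I(z)^mB(z)\le e^{2m+2+2\tau b}.
\]
The space $N_{\le b}$ is finite dimensional. Since $z^{-n}\le z^{-2b}z^n$ for $n\le b$, and $\tau b\ge t\ge4m+4$, we get
\begin{equation}\label{hom}
\Hom_\F(N_{\le b},N)(z)\le z^{-2b}N(z)^2\le e^{4m+4+6\tau b}\le e^{7\tau b}.
\end{equation}

Let $h=\lceil7\tau b\rceil$, so that $h\le8\tau b\le8t^{C-2}$. Then $(m+1)(4h+1)\le t^C-1$. We can therefore distribute the generators of $S$ into $m+1$ sets, in each of which the short generators have total weight at least $4h$. This writes $S=S_0\otimes\dots\otimes S_m$ as an algebra.

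Let $V_i\subset S_i$ be spanned by the products of $h$ distinct short generators. If these are chosen one at a time, the weight still available at each choice is at least $3h$. Thus
\[V_i(z)\ge(3h)^h/h!\ge3^h>e^{7\tau b}.\]
By \eqref{hom}, the degree preserving map $V_i\to\Hom_\F(N_{\le b},N)$ given by the action is not injective. Choose a non-zero homogeneous $s_i$ in its kernel. Its degree is at most $2kh\le16tb$, so $c=\sum\deg s_i$ satisfies $b+c\le t^2b$.

As $S$ is commutative, each $s_i$ annihilates the submodule $N'$ generated by $N_{\le b}$. The quotient $N/N'$ lies in degrees $>b$, so $\Tor_p^S(N',\F)\to\Tor_p^S(N,\F)$ is onto in degrees $\le b$. Applying Lemma \ref{tensor} to $N'$, we find that
\begin{equation}\label{zero}
\Tor_p^S(N,\F)\longrightarrow\Tor_p^S(N,D_c(S))
\end{equation}
is zero in degrees $\le b$, for $p\le m$.

The product of $J^\vee$ is $J$-linear for the diagonal action, and $D_c(S)\subset D_c(J)$ contains its unit. So our inclusion factors as
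\[B\otimes\F\longrightarrow B\otimes D_c(S)\longrightarrow D_{b+c}(J)\subset D_{t^2b}(J).\]
Since $I$ acts trivially on $D_c(S)$, we have
\[H_p\big(S;H_q(I;B\otimes D_c(S))\big)\cong\Tor_p^S\big(H_q(I;B),D_c(S)\big),\]
naturally in the second factor. The first arrow therefore induces a summand of \eqref{zero}, and Step 1 follows.

\smallskip

\emph{Step 2. Let $k\le b\le kt^{C-2m-4}$. For $q\le m$, the inclusion $D_b(G)\to D_{t^{2m+3}b}(G)$ induces zero on $H_q(J;-)$ in degrees $\le b$.}

Apply Step 1 to the numbers $2b,2t^2b,\dots,2t^{2m}b$, and use (H2) for $I\subset J$. We find that $D_{2b}(J)\to D_{2t^{2m+2}b}(J)$ induces zero on $H_q(J;-)$ in degrees $\le2b$.

By (H1), $D_b(G)$ is a sum of copies of $D_{b-y}(J)\subset D_{2b}(J)$, shifted down by $y\in[0,b]$. A class of degree $\le b$ in such a summand has degree $\le2b$ before the shift. It therefore dies in the shifted copy of $D_{2t^{2m+2}b}(J)$. This copy lies in $D_{t^{2m+3}b}(G)$, because $2t^{2m+2}b+y\le t^{2m+3}b$.

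\smallskip

\emph{Step 3.} Put $\beta_i=kt^{1+(2m+3)i}$. Then $\beta_0\ge b_0$, and by the choice of $C$, Step 2 applies to $\beta_0,\dots,\beta_m$. The bar complex shows that a map of $G\q J$-modules which is zero in degrees $\le b_0$ induces zero on $H_*(G\q J;-)$ in those degrees. So (H2) for $J\subset G$ applies to the inclusions
\[D_{\beta_0}(G)\to D_{\beta_1}(G)\to\dots\to D_{\beta_{m+1}}(G).\]
Their composite induces zero on $H_m(G;-)$ in degrees $\le b_0$.
\end{proof}

\subsection{Algebras of slow growth}
The degree of a rational function means the degree of its numerator minus that of its denominator.

\begin{Lemma}\label{slow}
Let $F$ be a finitely generated Hopf algebra of finite depth with $\log\dim F_{\le n}=o(\sqrt n)$. Then $F$ is elliptic and $F(z)$ is rational. Moreover $H_*(F;F^\vee)$ is one dimensional. It lies in $H_u$, where $u$ is the order of the pole of $F(z)$ at $1$, and has degree $-\deg F(z)$.
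\end{Lemma}

\begin{proof}
Suppose $F\ne\F$ is generated in degrees $\le w$. We first find a central primitive. Ordered square-free monomials in linearly independent primitives are linearly independent, as one sees by applying the iterated reduced coproduct. Suppose that every non-zero homogeneous primitive $x$ were followed by another with degree in $(\deg x,\deg x+w]$. There would then be $j$ independent primitives of degree $\le jw$, and $\dim F_{\le wj^2}\ge2^j$ for all $j$, against the hypothesis. So some $x$ is not followed in this way. The adjoint action preserves primitives, so the generators of $F$ act trivially on $x$, and $x$ is central.

Let $Z$ be the subalgebra generated by $x$, let $n=\deg x$, and put $F'=F\q Z$. Then $F(z)=Z(z)F'(z)$, and there are two cases.
\begin{enumerate}
\item $Z=\F[x]$. Then $x$ acts surjectively on $F^\vee$ with kernel $F'^\vee$. So $H_*(Z;F^\vee)=H_1$ is $F'^\vee$ shifted up by $n$.
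\item $Z=\F[x]/(x^h)$. Then $F^\vee$ is free over $Z$, and $x^{h-1}$ maps $F^\vee/xF^\vee$ isomorphically onto $F'^\vee$. So $H_*(Z;F^\vee)=H_0$ is $F'^\vee$ shifted down by $(h-1)n$.
\end{enumerate}
By (H2), $H_q(F;F^\vee)$ is $H_{q-1}(F';F'^\vee)$ in case (1) and $H_q(F';F'^\vee)$ in case (2), with degrees shifted by $-\deg Z(z)$. In particular $F'$ satisfies the hypotheses and we can repeat the construction. If it reaches $\F$ after finitely many steps, all the assertions follow.

Suppose that it does not. Case (1) lowers the depth, so it occurs finitely often, and after replacing $F$ by a quotient we may assume that it never occurs. The Hopf kernels $L_j$ of the maps from $F$ to its successive quotients are then finite dimensional and increasing, with top degrees $d_j\to\infty$. A finite dimensional Hopf algebra is Frobenius. So by (H1), $F^\vee$ is a free $L_j$-module on generators of degree $\le-d_j$. For the normal sub-Hopf algebra $L=\bigcup L_j$ this gives
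\[H_*(L;F^\vee)=\varinjlim H_*(L_j;F^\vee)=0.\]
By (H2), $H_*(F;F^\vee)=0$, a contradiction.
\end{proof}

\subsection{End of the proof}
Let $G$ have finite depth, and suppose that all its finitely generated sub-Hopf algebras grow subexponentially. We must show that $G$ is elliptic.

Choose a bar cycle $\zeta$ of degree $d$ representing a non-zero class in $H_m(G;G^\vee)$. Its coefficients lie in $D_b(G)$ for some $b\ge|d|$. Every finite subset of $G$ lies in a finite dimensional subcoalgebra, hence in a finitely generated sub-Hopf algebra. Let $F_0$ be one containing the elements of $G$ that occur in $\zeta$.

Let $F\supset F_0$ be any finitely generated sub-Hopf algebra. Then $\zeta$ represents a non-zero class in $H_m(F;G^\vee)$. By (H1), one of its components gives a non-zero class in $H_m(F;F^\vee)$ which comes from $D_b(F)$ and has degree in $[d,2b]$. Proposition \ref{key} now shows that
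\[\sum_{k\le n<2k}l_n(F)<r:=r(m,2b)\qquad\text{for every }k.\]
Counting monomials in the generators of $F^\vee$ gives
\[\dim F_{\le n}\le(n+1)^{r(1+\log_2n)}.\]
Thus Lemma \ref{slow} applies. It shows that $F$ is elliptic, that $F(z)$ has a pole of order exactly $m$ at $1$, and that $\deg F(z)\le-d$.

Choose such an $F$ with $\deg F(z)$ maximal, and let $F'\supset F$ be a finitely generated sub-Hopf algebra. By freeness, $F'(z)/F(z)$ is a power series with non-negative integer coefficients. It stays bounded as $z\to1$, so it is a polynomial, and by maximality it is constant. Hence $F'=F$. It follows that $G=F$, and $G$ is elliptic. \qed

\section{Topological preliminaries}

\subsection{Depth of loop space homology}
For $X$ simply connected, $H_*(\Omega X;\F)$ is a Hopf algebra in our sense. The depth theorem of \cite{rad,FHLT} assumes that $X$ has homology of finite type, which for $\M$ is part of what we must prove. The version we need has a short proof.

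\begin{Lemma}\label{depth}
Let $X$ be simply connected with $H_i(X;\F)=0$ for all large $i$. Then $G=H_*(\Omega X;\F)$ has finite depth. If $G$ has finite type, then $H_*(X;\F)$ is finite dimensional.
\end{Lemma}

\begin{proof}
Let $A$ be an Adams--Hilton model for the chains on $\Omega X$. It is an augmented chain algebra with $A_0=\F$, $H(A)=G$ and $\Tor^A(\F,\F)=H_*(X;\F)$. The right $A$-module $\F$ has a minimal semifree resolution $V\otimes A$, with $V\cong H_*(X;\F)$ and $dV\subset V\otimes\bar A$. See \cite{DGA} for these facts.

Let $n$ be the top degree of $V$ and $\varepsilon\in A^\vee$ the augmentation. The complex $V\otimes A^\vee$, which computes $\Tor^A(\F,A^\vee)$, vanishes above degree $n$. The elements of $V_n\otimes\varepsilon$ are cycles, since $d\varepsilon=0$ and $\bar A\varepsilon=0$. Hence $\Tor^A(\F,A^\vee)\ne0$.

Now compute the same group by the bar construction, filtered by word length. The filtration is exhaustive and bounded below, so its spectral sequence converges. The second page is $H_*(G;G^\vee)$, which is therefore non-zero.

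With coefficients in $\F$, the same spectral sequence bounds $\dim H_i(X;\F)$ by the dimension of the bar complex of $G$ in total degree $i$. This is finite if $G$ has finite type.
\end{proof}

\subsection{Finitely generated algebras}
Exponential growth was defined by an upper limit. Finite generation turns it into a bound in all large degrees.

\begin{Lemma}\label{liminf}
If $F$ is finitely generated and of exponential growth, there is $c>1$ with $\dim F_{\le n}\ge c^n$ for all large $n$.
\end{Lemma}

\begin{proof}
Put $a(n)=\dim F_{\le n}$, and let $F$ be generated in degrees $\le w$. A word of degree $\le jn$ in the generators is a product of $j$ words of degree $\le n+w$. So $a(jn)\le a(n+w)^j$. Letting $j\to\infty$ gives $a(n+w)\ge e^{\rho n}$ for all $n\geq1$, where $\rho=\limsup_i\frac1i\log a(i)>0$.
\end{proof}

\subsection{Loops of bounded length}\label{loops}
Let $\Omega^T\M$ be the space of piecewise smooth based loops of length at most $T$, for the metric lifted from $M$. The homology \emph{carried} by these loops is the image of $H_*(\Omega^T\M)$ in $H_*(\Omega\M)$. Approximation by broken geodesics \cite[\S\S16--17]{Mi1} shows two things. Every class is carried by some $\Omega^T\M$. Also, the inclusion of $\Omega^T\M$ factors up to homotopy through a finite complex of dimension $O(T)$.

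\section{Proof of Theorems A and B}

\begin{proof}[Proof of Theorem A]
The two cases exclude each other, since elliptic Hopf algebras grow polynomially. By Lemma \ref{depth}, the Algebraic Lemma applies to $G=H_*(\Omega X;\F)$. If $G$ is elliptic, it has finite type, and Lemma \ref{depth} shows that $X$ is $\F$-elliptic.

Otherwise $G$ contains a finitely generated $F$ of exponential growth. We may assume that the $1$-skeleton of $X$ is a point. By compactness, cycles representing the generators of $F$ lie in $\Omega K$ for a finite subcomplex $K$, which is simply connected. The image of $H_*(\Omega K;\F)$ is a subalgebra, so it contains $F$. Lemma \ref{liminf} gives (2).

Over $\Q$, the algebra $G$ is the enveloping algebra of $\pi_*(\Omega X)\otimes\Q$ \cite[Appendix]{MM}. The generators of $F$ then lie in the subalgebra generated by finitely many spherical classes, and we may take for $K$ the corresponding wedge of spheres.
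\end{proof}

The Corollary in the introduction is immediate.

\begin{proof}[Proof of Theorem B]
Apply Theorem A to $X=\M$. The covering projection identifies $\Omega\M$ with the component of contractible loops in $\Omega M$. So in case (2) the composite $K\to\M\to M$ satisfies the hypothesis of \eqref{pp}, and the entropy is positive. Hence $\M$ is $\F$-elliptic for every $\F$.

Take $\F=\Q$. The primitives of $H_*(\Omega\M;\Q)$ form $\pi_*(\Omega\M)\otimes\Q$. Each of the finitely many quotient maps in the definition of ellipticity has a one dimensional kernel on primitives. Thus $\pi_*(\M)\otimes\Q$ is finite dimensional. So is $H_*(\M;\Q)$, and therefore $\M$ has the rational homotopy type of a finite simply connected complex \cite[\S9]{RHT}, which is elliptic.

Suppose finally that $\pi_1(M)$ is infinite. We argue as in \cite{PP}. The group has subexponential growth \cite{D}, so it is amenable. For an infinite amenable group, the $k$-th $\ell_2$-Betti number vanishes if $H_k(\M;\Q)$ is finite dimensional \cite{E}. Hence all of them vanish. By Atiyah's index theorem for coverings \cite{At}, so do the Euler characteristic and the signature.
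\end{proof}

The same argument determines the growth of the homology carried by short loops.

\begin{Corollary}\label{length}
Let $M$ be a closed Riemannian manifold, and let $\beta(T)$ be the dimension of the subspace of $H_*(\Omega\M;\F)$ carried by $\Omega^T\M$. If $\M$ is $\F$-elliptic, $\beta(T)$ grows at most polynomially. Otherwise, and in particular if $H_*(\M;\F)$ is infinite dimensional, there is $c>1$ with $\beta(T)\ge c^T$ for all large $T$.
\end{Corollary}

\begin{proof}
The first assertion follows from \S\ref{loops}. For the second, take $F$ as in the proof of Theorem A. Its generators are carried by some $\Omega^{T_0}\M$. Lengths add under concatenation, so $F_{\le n}$ is carried by $\Omega^{nT_0}\M$. Now use Lemma \ref{liminf}.
\end{proof}

\begin{Remark}{\rm
Macarini and Schlenk \cite{MS} proved that exponential growth of $\beta(T)$, or of $\pi_1(M)$, forces every Reeb flow on the spherization of $T^*M$ to have positive topological entropy. So the conclusions of Theorem B hold as soon as one such Reeb flow has zero entropy.}
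\end{Remark}

\section{Proof of Theorem C}

Frauenfelder and Schlenk already show by an example that the hypothesis on a field matters for their proof \cite[Remarks 1.2]{FS}. To contradict their conjecture we need a closed manifold whose whole loop space homology is small. We obtain it by thickening a familiar complex.

\begin{proof}[Proof of Theorem C]
Let $\Lambda=\Z[t,t^{-1}]$. Let $Y$ be obtained from $S^1\vee S^3$ by attaching a $4$-cell along $t-2\in\Lambda\cong\pi_3(S^1\vee S^3)$. The cellular chain complex of $\widetilde Y$ is the sum of
\[\Lambda\xrightarrow{\,t-1\,}\Lambda\ \text{ in degrees }1,0
\qquad\text{and}\qquad
\Lambda\xrightarrow{\,t-2\,}\Lambda\ \text{ in degrees }4,3.\]
As an abelian group, $\Lambda/(t-2)\cong\Z[1/2]$. So the non-zero homology groups of $\widetilde Y$ are $\Z$ and $\Z[1/2]$, in degrees $0$ and $3$. Its non-zero cohomology groups with compact supports are $\Z$ and $\Z[1/2]$, in degrees $1$ and $4$.

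Embed a $4$-dimensional finite simplicial complex homotopy equivalent to $Y$ in $\mathbb R^{10}$. Let $W$ be a smooth regular neighbourhood and $M=\partial W$. By general position $M$ is connected and $\pi_1(M)=\pi_1(W)=\Z$. By Lefschetz duality, the non-zero groups $H_i(\widetilde W,\M)$ are $\Z$ for $i=9$ and $\Z[1/2]$ for $i=6$. The exact sequence of the pair gives
\[
H_i(\M;\Z)=\begin{cases}\Z&i=0,8,\\ \Z[1/2]&i=3,5,\\ 0&\text{otherwise.}\end{cases}
\]

If $\F$ has characteristic $2$, then $H^*(\M;\F)$ is the cohomology ring of $S^8$. Otherwise it has one basis element in each of the degrees $0,3,5,8$. Milnor's duality theorem \cite{Mi2} says that if an infinite cyclic covering of a closed oriented $n$-manifold has finite dimensional homology over $\F$, then the cup product $H^i\times H^{n-1-i}\to H^{n-1}\cong\F$ is non-singular. So in this case the ring is that of $S^3\times S^5$.

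Thus $\Ext_{H^*(\M;\F)}(\F,\F)$ is a polynomial algebra, either on one generator of total degree $7$ or on two of total degrees $2$ and $4$. The Eilenberg--Moore spectral sequence gives $\dim H_i(\Omega\M;\F)\le i+1$.

A finitely generated subgroup of $H_i(\Omega\M;\Z)$ therefore has rank at most $i+1$. For each prime $p$, its elements killed by $p$ form a space of dimension at most $\dim H_{i+1}(\Omega\M;\F_p)\le i+2$. So the subgroup is generated by $2i+3$ elements. By \S\ref{loops}, the homology carried by $\Omega^T\M$ is finitely generated and lies in degrees $O(T)$. This gives the last assertion.
\end{proof}

\begin{Remark}{\rm
When $\h=0$ and $\pi=\pi_1(M)$ has polynomial growth, denominators as in Theorem C are the only possible failure of finiteness. More precisely, $H_*(\M;\Z)$ has finite torsion subgroup, and $H_*(\M;\Z[1/N])$ is finitely generated over $\Z[1/N]$ for some $N$.

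Indeed $\pi$ is virtually nilpotent \cite{G2}, so $\Z[\pi]$ is Noetherian \cite{Ha} and $H_*(\M;\Z)$ is a Noetherian module. Its torsion subgroup thus has finite exponent, and it is finite by Theorem B for the fields $\F_p$. By Theorem B for $\Q$, the torsion-free quotient lies in a finite dimensional rational vector space. It is generated by finitely many vectors under a finitely generated group of rational matrices, and we take for $N$ a common denominator.}
\end{Remark}

\end{document}
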